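\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Act}{{\mathbb A}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\title[Arcs in the Mather quotient]{Real-Analytic Hamilton-Jacobi Equations whose Mather Quotient is not Totally Disconnected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a negative answer to Mather's question whether the quotient Aubry set of a $C^\infty$ Tonelli Lagrangian is totally disconnected. Our counterexamples are real-analytic. They are equations
$$|\nabla u-a(x)|^2=1$$
on the flat torus, or on any closed connected analytic Riemannian manifold, of dimension at least $69$.

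Our cost estimate resembles the non-homogeneous scaling of Andersson, Shahgholian and Weiss in a regime where the characteristic direction becomes long while the transversal directions shrink.

The construction also yields an analytic vector field with a chain recurrent point outside the Aubry set of its Ma\~n\'e Lagrangian.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Background.}

Let $M$ be a closed connected manifold and $L:TM\to\R$ a Tonelli Lagrangian. Thus $L$ is $C^2$, and on each fiber it is superlinear with positive definite Hessian. Let $H$ be its Hamiltonian. There is exactly one constant $c$, the critical value, for which $H(x,du)=c$ has a viscosity solution on $M$. We normalize $c=0$ and put
$$
h_t(x,y)=\inf_{\gamma(0)=x,\ \gamma(t)=y}\int_0^tL(\gamma,\dot\gamma),
\qquad h(x,y)=\liminf_{t\to\infty}h_t(x,y).
$$
The (projected) \emph{Aubry set} is $\mathcal A=\{x;\ h(x,x)=0\}$. On $\mathcal A$ the function
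$$\delta(x,y)=h(x,y)+h(y,x)$$
is a pseudo-metric. The associated metric space $(\mathcal Q,\delta)$ is the \emph{Mather quotient} \cite{M0}. It measures the non-uniqueness of solutions: a solution is determined by its values on $\mathcal A$, and the difference of two solutions induces a $1$-Lipschitz function on $\mathcal Q$.

The following question is due to Mather; see \cite{M2} and the introduction of \cite{FFR}.

\medskip
\noindent\textbf{Mather's Problem.} \textsl{If $L$ is $C^\infty$, is $\mathcal Q$ totally disconnected?}
\medskip

The answer is yes in dimensions at most three, by work of Mather \cite{M1} and of Fathi, Figalli and Rifford \cite{FFR}. It is yes in every dimension for mechanical and related Lagrangians (Sorrentino \cite{So}, and \cite{FFR}). Moreover, for smooth $L$ the part of $\mathcal Q$ that comes from fixed points and periodic orbits has Hausdorff dimension zero \cite{FFR}. For generic $L$ the quotient is finite \cite{BC}. Total disconnectedness also implies upper semi-continuity of the Aubry set with respect to $L$ \cite{Ber}.

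In the other direction, Burago, Ivanov and Kleiner \cite{BIK} and Mather \cite{M2} constructed examples in the spirit of Whitney's counterexample to the Morse-Sard theorem \cite{Wh}. In Mather's examples $\mathcal Q$ is an interval. These examples have finitely many derivatives, the number growing with the dimension. As far as we know, no $C^\infty$ example has been found.

A related question concerns the Ma\~n\'e Lagrangian $L_Y(x,v)=\frac12|v-Y(x)|^2$ of a vector field $Y$. Fathi asked whether its Aubry set equals the chain recurrent set of $Y$. For smooth $Y$ this is true in dimensions at most three; see \cite{FFR} for the question and the proof.

\subsection{Main Result and Ideas}

Both questions have a negative answer, even for analytic data.

\begin{thm}[Main Theorem]\label{main}
Let $m\ge1$ and let $M$ be a closed connected real-analytic Riemannian manifold of dimension $n\ge48m+21$. There is a real-analytic vector field $a$ on $M$ with the following properties. The Tonelli Hamiltonian $\frac12(|p-a(x)|^2-1)$ has critical value $0$, so that the critical equation is
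\begin{equation}\label{HJ}
|\nabla u-a(x)|^2=1\quad\textrm{in }M.
\end{equation}
Moreover, there are $c>0$ and a continuous map $\Psi:[0,1]^m\to\mathcal Q$ with
\begin{equation}\label{cube}
\delta(\Psi(p),\Psi(p'))\ge c|p-p'|\quad\textrm{for all }p,p'\in[0,1]^m.
\end{equation}
In particular $\mathcal Q$ contains a homeomorphic copy of $[0,1]^m$.
\end{thm}

\begin{thm}\label{mane}
For each $m\ge1$ there is a nowhere vanishing real-analytic vector field $Y$ on a closed connected real-analytic manifold $P$ of dimension $24m+10$ such that, for every smooth Riemannian metric on $P$,
\begin{itemize}
\item[(i)] the Mather quotient of $L_Y$ admits a continuous map $\Psi$ as in \eqref{cube};
\item[(ii)] some chain recurrent point of $Y$ is not in the Aubry set of $L_Y$.
\end{itemize}
\end{thm}

We have not optimized the dimensions. Our smallest example has dimension $34$, and we do not know the least dimension in which Mather's problem has a negative answer.

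The positive results above rest on Sard-type theorems for differences of solutions. No such theorem holds in general.

\begin{cor}
For $a$ as in Theorem \ref{main}, equation \eqref{HJ} has two viscosity solutions $u_0,u_1$ such that the critical values of $u_0-u_1$ contain an interval.
\end{cor}

\begin{proof}
Let $x_0,x_1\in\mathcal A$ represent two different points of $\Psi([0,1]^m)$, and put $u_i=h(x_i,\cdot)$. By Lemma \ref{wkam} these are solutions, and $u_0-u_1$ is differentiable with zero gradient at every point of $\mathcal A$. By the triangle inequality, $u_0-u_1$ induces a $1$-Lipschitz function on $\mathcal Q$. Its values at $x_0$ and $x_1$ differ by $\delta(x_0,x_1)>0$, and $\Psi([0,1]^m)$ is connected.
\end{proof}

Let us explain the idea by an analogy. Andersson, Shahgholian and Weiss \cite{ASW} studied \eqref{HJ}, with H\"older continuous $a$, by means of the scaling
$$u_r(x)=\frac{u(rx',r^{1-\beta}x_n)}{r^{1+\beta}}.$$
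For $a=e_n$ the rescaled equation is $|\nabla'u_r|^2+r^{2\beta}(\partial_nu_r)^2=2\partial_nu_r$. The non-degenerate direction $x_n$ thus acts as time. A displacement $r$ in the degenerate directions $x'$, spread over a time $r^{1-\beta}$, has cost of order $r^{1+\beta}$.

In \cite{ASW} one has $\beta\le1/2$, and the scaling is a tool for proving regularity. Our construction resembles the case $\beta>1$. The rescaled region is then a very long and thin tube. Smoothness of $a$ limits the structure in a small ball, and this is what rules out smooth examples of Whitney's type. Along a long tube, however, the flow has time to magnify details of size $r$ and inspect them.

We build a flow that stores a number $\pi=\sum_kb^{-k}\omega_k$. The digit $\omega_k$ is always kept at a transversal scale of at least $r=4^{-k}$. It is inspected at time intervals of order $3^k=r^{1-\beta}$, where $\beta=1+\log_43$. Tampering with this digit therefore costs a multiple of
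$$r^{1+\beta}=48^{-k},$$
while it changes $\pi$ by only $O(b^{-k})$. The numbers $3$ and $4$ do not depend on $b$, because a larger base can be paid for with more dimensions. For large $b$ it follows that increasing $\pi$ has a proportional cost. On the other hand, the flow performs carries, so passing between two expansions of the same number is free. This glues the Cantor set of expansions to an interval.

The difficulty is that the leading digits must not be left unattended while a remote digit is inspected. The Tower of Hanoi provides a schedule with this property.

Several ingredients are borrowed. The coding of stacks by Cantor sets and piecewise affine maps follows Moore \cite{Mo}. Making a computation invertible by recording its history is due to Bennett \cite{Ben}. Our version of the Tower of Hanoi appears in \cite{SGS}. Redundant digits go back to Avizienis \cite{Av}, and the idea of keeping frequently used digits near the head of a machine occurs in real-time counters \cite{SV}. We prove all that we need about these devices.

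Section \ref{machine} constructs a piecewise affine map. Section \ref{along} finds its free connections, and Section \ref{across} proves the cost estimate. Section \ref{proofs} passes to analytic flows and proves the theorems. The results that we quote are stated in the appendix.

\subsection{Notation}
We fix $m\ge1$ and put
$$b=254,\qquad d=8m+2.$$
In Sections \ref{machine}--\ref{across}, $|\cdot|$ is the maximum norm. Analytic means real-analytic, and curves are absolutely continuous. For a vector field $X$ and a curve $\gamma$ we write
$$\Act_X(\gamma)=\int|\dot\gamma-X(\gamma)|^2\,dt.$$
The positive constants $c$ and $C$ may change from line to line.

\section{A Tower of Hanoi with Digits}\label{machine}

We use three stacks, labelled $-1,0,1$. For $s=\pm1$, let $\mathsf a_s$ act on finite or infinite words $w$ over $\{-1,0,1\}$ as follows. The first letter that belongs to $\{0,s\}$ is replaced by the other element of $\{0,s\}$. If there is no such letter, $w$ is unchanged. Put
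$$\mathcal H(s,w)=(-s,\mathsf a_sw).$$
This map commutes with truncation of words.

\begin{lem}\label{cycle}
On the $2\cdot3^k$ pairs $(s,w)$ with $w$ of length $k$, the map $\mathcal H$ is a single cycle.
\end{lem}

\begin{proof}
Each $\mathsf a_s$ is an involution whose only fixed word is the constant word $(-s,\dots,-s)$. Join $w$ to $\mathsf a_sw$ whenever they differ. The resulting graph is connected, by induction on $k$. Indeed, the words with a given last letter form a copy of the previous graph, and $\mathsf a_s$ joins $(-s,\dots,-s,0)$ to $(-s,\dots,-s,s)$.

Two vertices have degree one and the others have degree two. So the graph is a path, whose edges come alternately from $\mathsf a_1$ and $\mathsf a_{-1}$. The map $\mathcal H$ runs back and forth along this path, pausing for one step at each end.
\end{proof}

Think of $w_k$ as the stack that holds the $k$-th disk. We need to perform $\mathcal H$ while seeing only a bounded amount of information near the tops of the stacks. For this purpose the order of the disks is stored as a linked list.

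\begin{definition}
A \emph{cell} contains
\begin{itemize}
\item a \emph{digit} in $\{-1,0,\dots,b\}^m$,
\item a \emph{link bit} in $\{0,1\}$,
\item a \emph{pointer} to one of the two stacks other than its own, stored as the difference of the labels modulo $3$.
\end{itemize}
There are $256^m\cdot4=2^d$ possible contents. We identify them with the points of $\{-1,1\}^d$.

A \emph{configuration} $\sigma$ consists of a \emph{state} $(s,q)\in\{\pm1\}\times\{-1,0,1\}$ and three infinite stacks of cells. Top cells have depth $1$. Configurations form a compact space in the product topology.
\end{definition}

The \emph{list} $C_1,C_2,\dots$ of $\sigma$ is defined recursively, together with auxiliary stack labels $p_k$. The cell $C_1$ is the top cell of stack $q$, and $p_1$ is its pointer.
\begin{itemize}
\item If $C_k$ has link bit $1$, then $C_{k+1}$ is the cell directly below $C_k$, and $p_{k+1}=p_k$.
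\item If $C_k$ has link bit $0$, then $C_{k+1}$ is the highest cell of stack $p_k$ not yet listed, and $p_{k+1}$ is the pointer of $C_{k+1}$.
\end{itemize}
Let $w_k$ be the stack of $C_k$ and $\omega_k$ its digit. Note that $p_k\ne w_k$, and that some cells may never be listed. Two properties follow directly from the definition.
\begin{itemize}
\item[(L1)] The cells above $C_k$ are among $C_1,\dots,C_{k-1}$. In particular $C_k$ has depth at most $k$.
\item[(L2)] The positions of $C_1,\dots,C_k$ depend only on $q$ and on the link bits and pointers of $C_1,\dots,C_{k-1}$.
\end{itemize}
The \emph{value} of $\sigma$ is
$$\pi(\sigma)=\sum_{k\ge1}b^{-k}\omega_k\in\R^m.$$

The \emph{carry rule} acts on an ordered pair of digits, separately in each of the $m$ coordinates, by
$$
(g,b)\mapsto(g+1,0)\ \textrm{ if }g<b,\qquad
(g,-1)\mapsto(g-1,b-1)\ \textrm{ if }g>-1.
$$
It leaves all other pairs $(g,g')$ unchanged, and it always preserves $g+g'/b$.

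\begin{definition}\label{step}
We define a map $T$ on configurations. The \emph{source} stack $i\in\{0,s\}$ is $q$ if $q\ne-s$. If $q=-s$, it is the pointer of the top cell of stack $q$. The \emph{target} stack $j$ is the other element of $\{0,s\}$.

Let $A$ be the top cell of stack $i$, let $B$ be the cell below $A$, and let $E$ be the top cell of stack $j$. Put $\nu=i$ if $A$ has link bit $1$, and otherwise let $\nu$ be the pointer of $A$. Do the following, in this order.
\begin{enumerate}
\item If $\nu=i$, give $B$ the pointer of $A$.
\item Move $A$ to the top of stack $j$. If $\nu\ne j$, give $A$ link bit $0$ and pointer $\nu$. If $\nu=j$, give $A$ link bit $1$ and the pointer of $E$, and apply the carry rule to the digits of $(A,E)$.
\item If $q\ne i$, give the top cell of stack $q$ the pointer $j$. If $q=i$, replace $q$ by $j$, and replace by $0$ each coordinate of the digit of $A$ that equals $b$. We call the last operation an \emph{overflow}.
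\item Replace $s$ by $-s$.
\end{enumerate}
The result is $T\sigma$. The vector $o(\sigma)\in\{0,1\}^m$ marks the coordinates in which an overflow occurred.
\end{definition}

\begin{prop}\label{rules}
For every configuration $\sigma$ the following hold.
\begin{itemize}
\item[(i)] The list of $T\sigma$ consists of the same cells, in the same order, as the list of $\sigma$. The pair $(s,w)$ is replaced by $\mathcal H(s,w)$.
\item[(ii)] Digits of listed cells change only through a carry in one pair $(C_\ell,C_{\ell+1})$ or an overflow in $C_1$. Hence
$$\pi(T\sigma)=\pi(\sigma)-o(\sigma).$$
\item[(iii)] For every $\ell$, the carry rule is applied to $(C_\ell,C_{\ell+1})$ infinitely often along the forward orbit of $\sigma$.
\end{itemize}
\end{prop}

\begin{proof}
If $w_k=-s$ for all $k$, then all listed cells have link bit $1$. The step changes only $s$, the pointer of $C_1$ and unlisted cells, so (i) and (ii) hold.

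Otherwise let $\ell$ be the first index with $w_\ell\ne-s$. If $\ell=1$, then $C_1=A$. If $\ell>1$, then $C_1,\dots,C_{\ell-2}$ have link bit $1$ and $C_{\ell-1}$ has link bit $0$. Thus $w_\ell=p_{\ell-1}=p_1=i$, and again $C_\ell=A$. In both cases $p_\ell$ is the pointer of $A$, and $w_{\ell+1}=\nu$.

By (3), the new list also begins with $C_1,\dots,C_{\ell-1},A$, where $A$ now lies on stack $j$. There are three cases for the next entry.
\begin{itemize}
\item If $\nu=i$, both lists continue with $B$, and in both $p_{\ell+1}$ is the old pointer of $A$.
\item If $\nu=j$, both lists continue with $E$, and in both $p_{\ell+1}$ is the pointer of $E$.
\item If $\nu=-s$, both lists continue with the highest unlisted cell of stack $-s$, and $p_{\ell+1}$ is its unchanged pointer.
\end{itemize}
From there on the two recursions coincide. This proves (i) and (ii).

The carry rule is applied to $(C_\ell,C_{\ell+1})$ whenever $(w_1,\dots,w_{\ell+1})=(-s,\dots,-s,0,s)$. So (iii) follows from Lemma \ref{cycle}.
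\end{proof}

We now realize $T$ by a piecewise affine map. The \emph{window} $\rho$ of a configuration consists of its state and the three words $\alpha_{-1},\alpha_0,\alpha_1$ formed by the top two cells of each stack. The map $T$ changes the state to some $(s',q')$ and replaces each $\alpha_i$ by a word $\alpha_i'$. This word has length $1$ on the source, $3$ on the target and $2$ on the remaining stack. These data, and also $o(\sigma)$, depend only on $\rho$.

For $v\in\{-1,1\}^d$ put $\psi_v(r)=(v+r)/4$, $r\in\R^d$. For a word $\alpha=v_1\dots v_l$ put $\psi_\alpha=\psi_{v_1}\circ\dots\circ\psi_{v_l}$. Let $Q=(-\frac12,\frac12)^d$. Then $\psi_v(Q)\subset Q$, and
\begin{equation}\label{sep}
\dist(\psi_\alpha(Q),\psi_{\tilde\alpha}(Q))\ge4^{-l}\quad\textrm{for distinct words $\alpha,\tilde\alpha$ of length }l.
\end{equation}
An infinite stack $S=v_1v_2\dots$ is coded by $\iota(S)=\sum_l4^{-l}v_l$, so that $|\iota(S)|\le1/3$.

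Choose six open unit intervals $I_{s,q}\subset\R$ at mutual distance at least $1$, and let $I'_{s,q}$ be their closed middle halves. For each window $\rho$ choose an affine map $g_\rho:I_{s,q}\to I'_{s',q'}$ with slope in $(0,\frac12]$, such that the images are pairwise disjoint. Put
$$D_\rho=I_{s,q}\times\prod_{i=-1}^1\psi_{\alpha_i}(Q),\qquad D=\bigcup_\rho D_\rho\subset\R^{3d+1}.$$
The boxes $D_\rho$ are disjoint. On $D_\rho$ we define
$$\Phi\big(y,(x^i)_i\big)=\big(g_\rho(y),(\psi_{\alpha_i'}\circ\psi_{\alpha_i}^{-1}(x^i))_i\big).$$
The first coordinate of $\Phi(x)$ determines $\rho$. Hence $\Phi$ is an analytic diffeomorphism of $D$ onto an open set.

Let $K\subset D$ be the compact set of points $(y,(\iota(S_i))_i)$, where $y$ lies in some $I'_{s,q}$ and the $S_i$ are arbitrary stacks. Each $x\in K$ determines a configuration $\sigma(x)$, and
$$\Phi(K)\subset K,\qquad\sigma(\Phi(x))=T\sigma(x).$$
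We write $\pi(x)=\pi(\sigma(x))$ for $x\in K$. The overflow vector $o(x)$ is defined and locally constant on all of $D$. Finally,
$$\Lambda=\bigcap_{t\ge0}\Phi^t(K)$$
is the compact set of points whose whole backward orbit lies in $K$.

\section{Free Connections in the Non-Degenerate Direction}\label{along}

In this section we only follow orbits. For $x,y\in K$ we write $x\rightsquigarrow y$ if there are $x_N\in K$ and integers $t_N\to\infty$ such that $x_N\to x$ and $\Phi^{t_N}(x_N)\to y$. In that case $y\in\Lambda$.

Let $\Omega$ be the compact space of sequences of digits in $\{0,\dots,b-1\}^m$. The map $\pi(\omega)=\sum_kb^{-k}\omega_k$ sends $\Omega$ onto $[0,1]^m$. We denote by $\mathbf 0$ and $\mathbf 1$ the sequences with values $(0,\dots,0)$ and $(1,\dots,1)$.

\begin{prop}\label{free}
There is a continuous map $\omega\mapsto z_\omega$ from $\Omega$ to $\Lambda$, with $\pi(z_\omega)=\pi(\omega)$, such that
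\begin{itemize}
\item[(i)] $z_\omega\rightsquigarrow z_{\omega'}$ whenever $\pi(\omega)=\pi(\omega')$;
\item[(ii)] there is $z^*\in\Lambda$ with $o(z^*)=(1,\dots,1)$ and $z_{\mathbf 1}\rightsquigarrow z^*\rightsquigarrow z_{\mathbf 0}$.
\end{itemize}
\end{prop}

\begin{proof}
A \emph{skeleton} is a configuration with its digits erased. The moves, link bits and pointers in Definition \ref{step} do not depend on the digits, so $T$ acts continuously on skeletons.

The bi-infinite orbits $(\kappa_t)_{t\in\Z}$ of skeletons form a non-empty compact space. Choose a minimal subset for the shift. Its image under $(\kappa_t)\mapsto(s,w)(\kappa_0)$ is closed and $\mathcal H$-invariant, so by Lemma \ref{cycle} it contains every pair $(s,w)$.

Fix an orbit in this minimal set for which $w(\kappa_0)$ contains each of the three letters infinitely often. The same is then true of every $w(\kappa_t)$, so every cell of every $\kappa_t$ is listed. By minimality there are $t_l\to\infty$ with
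\begin{equation}\label{rec}
\kappa_{t+t_l}\to\kappa_t\quad\textrm{for every }t\in\Z.
\end{equation}

Let $\kappa_t[\omega]$ be the configuration obtained by writing $\omega_k$ into $C_k$ for all $k$. It depends continuously on $\omega$. Each position in $\kappa_t$ is occupied by some $C_k$, so (L2) and \eqref{rec} give
\begin{equation}\label{rec2}
\kappa_{t+t_l}[\omega]\to\kappa_t[\omega]\quad\textrm{for every }t\in\Z.
\end{equation}
For $\omega\in\Omega$ no digit is ever changed, so $(\kappa_t[\omega])_t$ is a $T$-orbit. Since the $g_\rho$ are contractions, it lifts to a unique bi-infinite $\Phi$-orbit in $K$. Let $z_\omega$ be its point at time $0$.

Along any orbit in $K$, the coordinate $y$ is determined up to $2^{-l}$ by the preceding $l$ windows. Therefore $z_\omega$ is continuous in $\omega$. Together with \eqref{rec2}, the same remark shows that for $x\in K$ and $\bar\omega\in\Omega$,
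\begin{equation}\label{attract}
\sigma(\Phi^t(x))=\kappa_t[\bar\omega]\ \textrm{ for all large }t
\quad\Longrightarrow\quad\Phi^{t_l}(x)\to z_{\bar\omega}.
\end{equation}

To prove (i), let $\pi(\omega)=\pi(\omega')$. In each coordinate the two expansions are either equal or, in one order or the other, of the form
$$(\dots,g,b-1,b-1,\dots)\quad\textrm{and}\quad(\dots,g+1,0,0,\dots),\qquad 0\le g\le b-2.$$
For large $N$, define $\omega^N$ by changing the $N$-th digit of $\omega$ in those coordinates where the expansions differ: replace $b-1$ by $b$, and $0$ by $-1$. Let $x_N\in K$ have configuration $\kappa_0[\omega^N]$ and the same coordinate $y$ as $z_\omega$. Then $x_N\to z_\omega$.

By Proposition \ref{rules}, the exceptional entry in each such coordinate travels toward the front of the list, through the carries
$$(b-1,b)\mapsto(b,0)\qquad\textrm{or}\qquad(0,-1)\mapsto(-1,b-1).$$
It disappears at the first place where the expansions differ, and no overflow occurs. So after finitely many steps the digits form a sequence $\bar\omega^N\in\Omega$ that agrees with $\omega'$ in the first $N$ places. By \eqref{attract}, $\Phi^{t_l}(x_N)\to z_{\bar\omega^N}$ as $l\to\infty$. Since $z_{\bar\omega^N}\to z_{\omega'}$, a diagonal choice of $l$ proves (i).

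For (ii), start from $\mathbf 1$, replace the $N$-th digit by $(b,\dots,b)$, and define $x_N$ as before. The exceptional digit advances by at most one place per step. It eventually reaches $C_1$ and overflows, at a time $t_N^*$ that tends to infinity with $N$. Afterwards the digits form a sequence in $\Omega$ that begins with $N$ zeros. Let $z^*$ be a limit point of $\Phi^{t_N^*}(x_N)$. Then $o(z^*)=(1,\dots,1)$ and $z_{\mathbf 1}\rightsquigarrow z^*$. Finally $z^*\rightsquigarrow z_{\mathbf 0}$ by \eqref{attract}.
\end{proof}

\section{The Cost of Moving in Degenerate Directions}\label{across}

We now allow errors transversal to the orbits. The constant in the next estimate does not depend on the number of steps. So $\pi$ cannot be changed cheaply by drifting slowly for a long time.

\begin{prop}\label{cost}
Let $x_0,\dots,x_J\in D$, with $x_0,x_J\in K$. Assume that $\epsilon_t:=|x_{t+1}-\Phi(x_t)|<1/16$ for $0\le t<J$. Then
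$$
\Big|\pi(x_J)-\pi(x_0)+\sum_{t=0}^{J-1}o(x_t)\Big|\le C\sum_{t=0}^{J-1}\epsilon_t^2,
$$
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
Put $\epsilon_t=0$ for all other integers $t$. Let $\rho_t$ be the window with $x_t\in D_{\rho_t}$.

The points $x_t$ need not lie in $K$. We attach configurations $\sigma_t$ to them by backward recursion, starting from $\sigma_J=\sigma(x_J)$. Given $\sigma_{t+1}$, let $\alpha_i,\alpha_i'$ be the words belonging to $\rho_t$. From stack $i$ of $\sigma_{t+1}$ remove as many top cells as $\alpha_i'$ has letters, and put $\alpha_i$ on top. Together with the state of $\rho_t$, this defines $\sigma_t$. Its window is $\rho_t$.

We compare $\sigma_t$ with
$$\hat\sigma_0=\sigma(x_0),\qquad\hat\sigma_t=T\sigma_{t-1}\quad(1\le t\le J).$$

\medskip
\noindent\textbf{Claim 1:} \textsl{The configurations $\hat\sigma_t$ and $\sigma_t$ have the same window. For $t\ge1$ they differ at most in the third cell of the target stack of the step $\sigma_{t-1}\mapsto T\sigma_{t-1}$.}

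\smallskip
\noindent\textsl{Proof of Claim 1:} For $t=0$ both windows are $\rho_0$. Let $t\ge1$, and let $\alpha_i'$ belong to $\rho_{t-1}$. By construction, the two configurations agree below the words $\alpha_i'$. We have $\Phi(x_{t-1})^i\in\psi_{\alpha_i'}(Q)$, $x_t\in D_{\rho_t}$ and $\epsilon_{t-1}<1/16$. By \eqref{sep}, the letters of $\alpha_i'$ at depth at most $2$ agree with those of $\sigma_t$. The states agree because the intervals $I_{s,q}$ are separated. Only the third letter on the target remains. This proves Claim 1.

\medskip
We say that there is a \emph{fault of level $k$} at time $t$ if $k$ is the first index for which $C_k$ has different contents in $\hat\sigma_t$ and $\sigma_t$. By (L2), the cells $C_1,\dots,C_k$ then have the same positions in both configurations. Also,
\begin{equation}\label{damage}
|\pi(\sigma_t)-\pi(\hat\sigma_t)|\le(b+1)\sum_{l\ge k}b^{-l}\le2b^{1-k}.
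\end{equation}
If there is no fault at time $t$, the two values are equal.

\medskip
\noindent\textbf{Claim 2:} \textsl{If there is a fault of level $k$ at time $t$, then}
\begin{equation}\label{tube}
\sum_{u=t-1}^{t+3^{k+1}}\epsilon_u\ge4^{-k}.
\end{equation}

\noindent\textsl{Proof of Claim 2:} We use induction on $k$. Suppose first that a fault of level less than $k$ occurs at a time in $(t,t+2\cdot3^k]$. Then \eqref{tube} follows from the estimate for that fault, because $2\cdot3^k+3^k=3^{k+1}$.

Assume now that there is no such fault. During this period the cells $C_1,\dots,C_k$ of $\sigma_u$ move exactly as under $T$, and $(s,w_1,\dots,w_k)$ follows the cycle of Lemma \ref{cycle}.

Let $d_u$ be the depth of $C_k$ in $\sigma_u$. Then $d_u\le k$ by (L1), and $d_t\ge3$ by Claim 1. Let $t'$ be the first time $u\ge t$ at which $d_u=2$ or $u=J$. The cycle contains a word in which $w_k$ differs from all of $w_1,\dots,w_{k-1}$, and for this word $C_k$ is a top cell. Until $C_k$ is moved, its depth changes by at most one per step. Hence
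$$t'\le t+2\cdot3^k.$$

Let $t\le u<t'$. The cell $C_k$ lies below the window of $\sigma_u$, so $T$ neither moves nor alters it. It is not the third cell of the target in $T\sigma_u$ either, since that cell has depth $2$ in $\sigma_u$. By Claim 1, $C_k$ therefore stays on one stack $i$ and keeps one content $v$ in $\sigma_t,\dots,\sigma_{t'}$.

For $t\le u\le t'$, let $U_u$ be the word formed by the top $d_u$ cells of stack $i$ in $\sigma_u$. It ends with $v$. Define the magnified coordinate
$$r_u=\psi_{U_u}^{-1}(x_u^i).$$
For $u<t'$ the cells above $C_k$ have the same contents in $T\sigma_u$ and $\sigma_{u+1}$, by (L1) and the absence of faults of lower level. So $U_{u+1}$ arises from $U_u$ by replacing the initial word $\alpha_i$ by $\alpha_i'$. This means that $\Phi(x_u)^i=\psi_{U_{u+1}}(r_u)$, and hence
\begin{equation}\label{drift}
|r_{u+1}-r_u|\le4^k\epsilon_u\quad(t\le u<t').
\end{equation}

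At time $t'$, either $U_{t'}$ is a word of the window $\rho_{t'}$, or $t'=J$ and $\sigma_J=\sigma(x_J)$. In both cases
\begin{equation}\label{end}
|r_{t'}|\le\tfrac12.
\end{equation}

Let $\hat U$ be the word formed by the top $d_t$ cells of stack $i$ in $\hat\sigma_t$. It differs from $U_t$ exactly in its last letter $\hat v$. Thus
$$\psi_{\hat U}^{-1}(x_t^i)=r_t+v-\hat v,\qquad|v-\hat v|=2.$$
If $t=0$, then $x_0^i\in\psi_{\hat U}(Q)$. If $t\ge1$, then by Claim 1 the word $\hat U$ is the three-letter word written in the preceding step, so $\Phi(x_{t-1})^i\in\psi_{\hat U}(Q)$. In both cases $|r_t+v-\hat v|\le\frac12+4^k\epsilon_{t-1}$, and therefore
\begin{equation}\label{start}
|r_t|\ge\tfrac32-4^k\epsilon_{t-1}.
\end{equation}
Now \eqref{drift}, \eqref{end} and \eqref{start} give $4^k\sum_{u=t-1}^{t'-1}\epsilon_u\ge1$. This proves Claim 2.

\medskip
The sum in \eqref{tube} has at most $3^{k+2}$ terms. By the Cauchy-Schwarz inequality, a fault of level $k$ at time $t$ forces
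$$\sum_{u=t-1}^{t+3^{k+1}}\epsilon_u^2\ge\frac{16^{-k}}{3^{k+2}}=\frac{48^{-k}}9.$$
This is the cost $r^{1+\beta}$ from the introduction. For fixed $k$, each index $u$ occurs in at most $3^{k+2}$ of these sums. The number of faults of level $k$ is therefore at most $81\cdot144^k\sum_u\epsilon_u^2$.

By Proposition \ref{rules}(ii), $\pi(\hat\sigma_{t+1})=\pi(\sigma_t)-o(x_t)$. Summing over $t$ gives
$$\pi(x_J)-\pi(x_0)+\sum_{t=0}^{J-1}o(x_t)=\sum_{t=0}^J\big(\pi(\sigma_t)-\pi(\hat\sigma_t)\big).$$
By \eqref{damage}, the norm of the right-hand side is at most
$$162\,b\sum_{k\ge1}\Big(\frac{144}b\Big)^k\sum_u\epsilon_u^2.$$
The series converges because $b=254$.
\end{proof}

\section{Analytic Realization (Proof of Main Theorem)}\label{proofs}

\subsection{Outline of the argument}

It remains to transfer Propositions \ref{free} and \ref{cost} to a closed analytic manifold. Cut-off functions are not available, so we proceed as follows.

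\smallskip
\noindent\textbf{Step 1)} We suspend $\Phi$ to an analytic flow on an open manifold. Proposition \ref{cost} then bounds the action of curves that stay near the suspension of $K$.

\smallskip
\noindent\textbf{Step 2)} We close up the manifold by doubling, and add two circle variables. The first makes it expensive to leave the good region and return. The second removes the zeros of the vector field.

\smallskip
\noindent\textbf{Step 3)} We deduce Theorem \ref{mane}.

\smallskip
\noindent\textbf{Step 4)} We embed the result in $M$ and define $a$.

\subsection{Proof of the Main Theorem}

For $x,y\in K$ put
$$G(x,y)=\min\Big\{1,\ \max_{1\le\mu\le m}\big(\pi^\mu(y)-\pi^\mu(x)+o^\mu(x)\big)\Big\}.$$

\medskip
\noindent\textbf{Step 1.} Glue $D\times(0,1)$ to $\R^{3d+1}\times(-\frac13,\frac13)$ by the map
$$(x,t)\mapsto(x,t)\ \textrm{ for }t<\tfrac13,\qquad(x,t)\mapsto(\Phi(x),t-1)\ \textrm{ for }t>\tfrac23.$$
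This map is an analytic diffeomorphism between open sets, and its graph is closed in the product of the two pieces. We obtain a connected Hausdorff analytic manifold $W$ of dimension $3d+2$. By Lemma \ref{analytic} we may regard $W$ as properly embedded in a Euclidean space.

The coordinate $t$ defines a map $\tau:W\to\R/\Z$ and an analytic vector field $X=\partial_t$, with local flow $\varphi_t$. We identify $\{\tau=0\}$ with $\R^{3d+1}$, so that $\varphi_1=\Phi$ on $D$. The set
$$Z=\bigcup_{0\le t\le1}\varphi_t(K)$$
is compact and forward invariant, and $Z\cap\{\tau=0\}=K$. Choose a compact neighborhood $\mathcal N$ of $Z$ such that $\mathcal N\cap\{\tau=0\}\subset D$ and $\varphi_t$ is defined on $\mathcal N$ for $0\le t\le2$.

\medskip
\noindent\textbf{Claim 1:} \textsl{Every curve $\gamma:[0,S]\to\mathcal N$ from $x\in K$ to $y\in K$, with $S\ge1$, satisfies $\Act_X(\gamma)\ge cG(x,y)$.}

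\smallskip
\noindent\textsl{Proof of Claim 1:} Since $G\le1$, we may assume that $\Act_X(\gamma)$ is less than a small constant. Let $\tilde\tau$ be the real lift of $\tau\circ\gamma$ with $\tilde\tau(0)=0$. As $X\tau=1$, for $s<s'$ we have
\begin{equation}\label{clock}
|\tilde\tau(s')-\tilde\tau(s)-(s'-s)|\le C\big((s'-s)\,\Act_X(\gamma|_{[s,s']})\big)^{1/2}.
\end{equation}
So $J=\tilde\tau(S)$ is a positive integer. Choose $0=s_0<\dots<s_J=S$ with $\tilde\tau(s_t)=t$. Put $x_t=\gamma(s_t)\in D$ and $A_t=\Act_X(\gamma|_{[s_t,s_{t+1}]})$.

By \eqref{clock}, the length $l_t=s_{t+1}-s_t$ satisfies $l_t\le2$ and $|l_t-1|\le CA_t^{1/2}$. The field $X$ is bounded and Lipschitz on the compact set $\varphi_{[0,2]}(\mathcal N)$. Gronwall's inequality gives $|x_{t+1}-\varphi_{l_t}(x_t)|\le CA_t^{1/2}$. Consequently
$$|x_{t+1}-\Phi(x_t)|\le CA_t^{1/2}.$$
On compact subsets of $\{\tau=0\}$ the ambient distance is comparable to the maximum norm, so Proposition \ref{cost} applies. All vectors $o(x_t)$ have non-negative entries. Hence $G(x,y)\le C\sum_tA_t$, which proves Claim 1.

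\medskip
\noindent\textbf{Step 2.} Let $\phi(x)=|x|^2$ in the embedding of $W$. This is a proper analytic function. Choose a regular value $R$ so large that $\mathcal N$ lies in one component of $\{\phi<R\}$. Then
$$\{(x,\lambda)\in W\times\R;\ \phi(x)+\lambda^2=R\}$$
is a closed analytic manifold, and the analytic vector field
$$X'=2\lambda^2X-\lambda(X\phi)\partial_\lambda$$
is tangent to it. We identify the sheet $\{\lambda>0\}$ with $\{\phi<R\}$. There $X'=2(R-\phi)X$. Let $W'$ be the component of the closed manifold that contains $\mathcal N$. By Lemma \ref{time}, Claim 1 also holds for $X'$, for curves of sufficiently long duration.

Choose an open set $\mathcal N'\supset Z$ whose closure lies in the interior of $\mathcal N$. A curve with $\Act_{X'}\le1$ moves at most $t\sup|X'|+\sqrt t$ in time $t$. It therefore needs at least some fixed time $t_0\in(0,1]$ to get from $\overline{\mathcal N'}$ to $W'\setminus\mathcal N$. By polynomial approximation, choose an analytic function $V>0$ on $W'$ with
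$$V\le\tfrac1{32}\ \textrm{ on }Z,\qquad V\ge1+7/t_0\ \textrm{ on }W'\setminus\mathcal N'.$$

Let $P=W'\times\T^2$, with angle variables $(\xi,\theta)$ and the product metric. Its dimension is $3d+4=24m+10$. Define
$$Y=X'+\cos\xi\,\big(V+\sin^2\xi-\tfrac1{16}\big)\partial_\xi+(V-\sin\theta)\partial_\theta.$$
This analytic field has no zeros, because $X'\ne0$ on $\mathcal N$ and $V>1$ outside $\mathcal N$.

\medskip
\noindent\textbf{Claim 2:} \textsl{There is a continuous map $x\mapsto\tilde x$ from $\Lambda$ to $P$ such that, for $x,y\in\Lambda$:}
\begin{itemize}
\item[(a)] \textsl{if $x\rightsquigarrow y$, there are orbit segments of $Y$ whose durations tend to infinity and whose initial and final points tend to $\tilde x$ and $\tilde y$;}
\item[(b)] \textsl{every curve $\gamma$ in $P$ from $\tilde x$ to $\tilde y$ of sufficiently long duration satisfies $\Act_Y(\gamma)\ge cG(x,y)$.}
\end{itemize}

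\noindent\textsl{Proof of Claim 2:} Put $\zeta=\sin\xi$, and consider the rectangle
$$\mathcal R=\{|\xi|<\tfrac\pi2,\ -\tfrac14\le\zeta\le-\tfrac18,\ 0\le\theta\le\tfrac\pi6\}.$$
Since $0<V\le1/32$ on $Z$, the field points into $\mathcal R$ on all four sides. So $Z\times\mathcal R$ is forward invariant. With $\eta=\operatorname{artanh}\zeta$, the equations in the fiber are
$$\dot\eta=V+\tanh^2\eta-\tfrac1{16},\qquad\dot\theta=V-\sin\theta.$$
On $\mathcal R$ the derivatives of the right-hand sides, with respect to $\eta$ and $\theta$ respectively, are at most $-1/5$. Thus the flow contracts the fibers $\mathcal R$ exponentially.

It follows that above each $x\in\Lambda$ there is exactly one point $\tilde x$ whose whole backward orbit stays in $Z\times\mathcal R$. These points form a compact set, so $x\mapsto\tilde x$ is continuous.

Suppose that $x\rightsquigarrow y$. Lift the corresponding orbit segments in $Z$, starting each lift with the fiber coordinates of $\tilde x$. Every limit of their final points lies above $y$ and has its backward orbit in $Z\times\mathcal R$. It therefore equals $\tilde y$. This proves (a).

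For (b), put $\mu_0=\frac7{16}\cdot\frac3{16}$. We may assume that $\Act_Y(\gamma)<\mu_0$. Along $\gamma$,
$$\dot\zeta=(1-\zeta^2)\big(V+\zeta^2-\tfrac1{16}\big)+e,\qquad\int e^2<\mu_0.$$
The first term is at least $\mu_0$ where $\frac12\le|\zeta|\le\frac34$. During a time interval of length $l>0$ spent in this region, the increment of $\zeta$ therefore exceeds
$$\mu_0l-\sqrt{\mu_0l}\ge-\tfrac14.$$
So $\zeta$ cannot cross $[\frac12,\frac34]$ or $[-\frac34,-\frac12]$ downward. Since $|\zeta|\le\frac14$ at both ends of $\gamma$, we have $|\zeta|<\frac34$ throughout.

Suppose that the projection of $\gamma$ to $W'$ leaves $\mathcal N$. Then it spends a time interval of length $t_0$ outside $\mathcal N'$. During this interval $\zeta$ increases by at least $\frac7{16}\cdot7-1>2$, which is impossible. Hence the projection stays in $\mathcal N$. Its action $\Act_{X'}$ is at most $\Act_Y(\gamma)$, so (b) follows from Claim 1.

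\medskip
\noindent\textbf{Step 3 (proof of Theorem \ref{mane}).} All Riemannian metrics on $P$ are comparable, so Claim 2 holds for each of them. By Lemma \ref{wkam} and Claim 2, the Lagrangian $L_Y$ has critical value $0$, and for $x,y\in\Lambda$
\begin{equation}\label{barrier}
h(\tilde x,\tilde y)\ge c\max\{G(x,y),0\},\qquad h(\tilde x,\tilde y)=0\ \textrm{ if }x\rightsquigarrow y.
\end{equation}

By Proposition \ref{free}(i), every $\tilde z_\omega$ belongs to $\mathcal A$, and its class in $\mathcal Q$ depends only on $\pi(\omega)$. We define $\Psi(\pi(\omega))$ to be this class. The map $\Psi\circ\pi$ is continuous, since $h$ and $\omega\mapsto\tilde z_\omega$ are continuous. As $\pi:\Omega\to[0,1]^m$ is a continuous surjection of compact metric spaces, $\Psi$ is continuous. The first part of \eqref{barrier}, applied in both directions, gives
$$\delta(\tilde z_\omega,\tilde z_{\omega'})\ge c\max_\mu|\pi^\mu(\omega)-\pi^\mu(\omega')|.$$
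This is \eqref{cube}, and (i) is proved.

For (ii), note that $G(z^*,z^*)=1$. By \eqref{barrier}, $\tilde z^*\notin\mathcal A$. We show that $\tilde z^*$ is chain recurrent.

For a word $\alpha$ of length $N$ over $\{0,\dots,b-1\}$, let $\underline\alpha\in\Omega$ be the sequence each of whose coordinates is $\alpha$ followed by zeros. Define $\overline\alpha$ in the same way, with $b-1$ in place of zero. Given $\epsilon>0$, choose $N$ so large that $\tilde z_{\underline\alpha}$ and $\tilde z_{\overline\alpha}$ are $\epsilon$-close for all $\alpha$. If $\alpha^+$ is the lexicographic successor of $\alpha$, then $z_{\overline\alpha}\rightsquigarrow z_{\underline{\alpha^+}}$ by Proposition \ref{free}(i).

Running through all $\alpha$ in order leads from $z_{\mathbf 0}$ to $z_{\mathbf 1}$. The relations $z_{\mathbf 1}\rightsquigarrow z^*\rightsquigarrow z_{\mathbf 0}$ close the loop. By Claim 2(a), we obtain a chain from $\tilde z^*$ to itself with arbitrarily long orbit segments and jumps less than $3\epsilon$. This proves Theorem \ref{mane}.

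\medskip
\noindent\textbf{Step 4.} Since $n\ge48m+21=2\dim P+1$, Lemma \ref{analytic} allows us to regard $P$ as an analytic submanifold of $M$. By the same lemma, $Y$ extends analytically to $M$, and there is an analytic function $U$ with $U=0$ on $P$ and $U\ge c\dist(\cdot,P)^2$ on $M$. Define
$$a=-\frac{Y}{\sqrt{|Y|^2+U}}.$$
This field is analytic because $Y\ne0$ on $P$. The Lagrangian of $\frac12(|p-a|^2-1)$ is
\begin{equation}\label{lag}
\begin{aligned}
L(x,v)&=\tfrac12|v+a(x)|^2+\tfrac12(1-|a(x)|^2)\\
&\ge\tfrac12|v+a(x)|^2+c\dist(x,P)^2.
\end{aligned}
\end{equation}
On $P$ we have $-a=Y_1:=Y/|Y|$, and $L$ vanishes along the orbits of $Y_1$. By Lemma \ref{wkam} the critical value is $0$. By Claim 2(a), $h(\tilde x,\tilde y)=0$ whenever $x\rightsquigarrow y$.

Let $\Pi$ be the nearest point projection onto $P$. It is smooth on $\{\dist(\cdot,P)\le r_0\}$ for some $r_0>0$. A curve with $\int L\le1$ needs a fixed positive time to cross the shell $\{r_0/2\le\dist(\cdot,P)\le r_0\}$. By \eqref{lag}, such a crossing has a fixed positive cost. So a curve $\gamma$ that starts on $P$ and has small action stays in the domain of $\Pi$.

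The smooth expression $d\Pi_x(-a(x))-Y_1(\Pi(x))$ vanishes on $P$. Hence
$$|d\Pi_x(v)-Y_1(\Pi(x))|\le C|v+a(x)|+C\dist(x,P),$$
and therefore
$$\Act_{Y_1}(\Pi\circ\gamma)\le C\int L(\gamma,\dot\gamma).$$
Lemma \ref{time} and Claim 2(b) now give the lower bound in \eqref{barrier} for $L$. Thus both parts of \eqref{barrier} hold for $L$, and the construction of $\Psi$ in Step 3 applies without change. The Main Theorem is proved. \qed

\section{Appendix: Facts on Weak KAM Theory and Analytic Manifolds.}

We collect the standard results used above. For the first lemma see \cite{Fa} and \cite{FS}.

\begin{lem}\label{wkam}
Let $L$ be a Tonelli Lagrangian on a closed connected manifold, with critical value $c$.
\begin{itemize}
\item[(i)] The functions $h_t+ct$, $t\ge1$, are uniformly bounded and uniformly Lipschitz. In particular $c=0$ if $L\ge0$ and $L$ vanishes along some curve defined on $[0,\infty)$.
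\item[(ii)] If $c=0$, then $h$ is Lipschitz and satisfies $h(x,z)\le h(x,y)+h(y,z)$. Each $h(x,\cdot)$ is a viscosity solution of the critical equation.
\item[(iii)] At each point of $\mathcal A$, all viscosity solutions of the critical equation are differentiable and have the same differential.
\end{itemize}
\end{lem}

\begin{lem}\label{time}
Let $X$ be a vector field and let $g$ be a continuous function with $0<g_0\le g\le g_1$ along a curve $\gamma$. Then $\gamma$ has a reparametrization $\tilde\gamma$ with $\Act_X(\tilde\gamma)\le g_0^{-1}\Act_{gX}(\gamma)$. Its duration is at least $g_0$ times that of $\gamma$.
\end{lem}

\begin{proof}
Put $d\tilde t=g(\gamma)\,dt$. Then $|d\gamma/d\tilde t-X|^2\,d\tilde t=g^{-1}|\dot\gamma-gX|^2\,dt$.
\end{proof}

\begin{lem}\label{analytic}
\begin{itemize}
\item[(i)] Every connected, Hausdorff, second countable analytic manifold has a proper analytic embedding in a Euclidean space.
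\item[(ii)] A closed analytic manifold $P$ embeds analytically in every analytic manifold of dimension at least $2\dim P+1$.
\item[(iii)] Let $P$ be a closed analytic submanifold of a closed analytic Riemannian manifold $M$. Every analytic vector field on $P$ extends analytically to $M$. There is an analytic function $U$ on $M$ with $U=0$ on $P$ and $U\ge c\dist(\cdot,P)^2$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is Grauert's theorem \cite{Gr}.

For (ii), embed $P$ smoothly in an analytic chart, by Whitney's embedding theorem. Using (i), approximate this embedding in $C^1$ by the restriction of a polynomial map.

For (iii) we use Cartan's Theorems A and B \cite{Ca}, which apply because of (i). By Theorem B, analytic functions on $P$ extend to $M$. To extend a vector field, embed $M$ in a Euclidean space, extend the components, and project orthogonally onto $TM$. By Theorem A and compactness, the ideal sheaf of $P$ is generated by finitely many global analytic functions $f_l$. Their common zero set is $P$, and their differentials span the conormal bundle of $P$. Take $U=\sum_lf_l^2$.
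\end{proof}

\end{document}
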